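\documentclass[11pt]{article}
\usepackage{amssymb, mathtools, amsthm}
\usepackage{enumerate}
\usepackage[round]{natbib}
\usepackage[T1]{fontenc}
\usepackage{parskip}
\usepackage{geometry}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{coro}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}

\newcommand{\twome}{2^{\omega}}
\newcommand{\Dp}{\mathcal{D}_p}
\newcommand{\Rp}{\mathcal{R}_p}
\newcommand{\PP}{\mathsf{P}}
\newcommand{\NP}{\mathsf{NP}}
\newcommand{\Alg}{\mathcal{A}}
\newcommand{\dg}[1]{\mathbf{#1}}

\title{Rigidity of the polynomial-time degrees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\begin{abstract}
We show that the polynomial-time Turing degrees of all sets of binary strings have no automorphism other than the identity. Moreover, no two distinct cones in this structure are isomorphic.
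\end{abstract}
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
Polynomial-time Turing reducibility $\leq_p$, introduced by \citet{Cook}, is the standard way to say that one problem can be solved efficiently with the help of another. Problems are sets of binary strings, which we identify with infinite binary sequences, or {\em reals}. Let $\Dp$ be the partial order of the $\leq_p$-degrees of all reals, and let $\Rp$ be the ideal formed by the degrees of the computable reals. The study of these orders goes back to \citet{Ladner}.

A basic question about a degree structure is whether it is {\em rigid}, in the sense that its only automorphism is the identity. \citet{HS} considered this question for $\Rp$ and related structures, and found an ideal of $\Rp$ which is not rigid. For the Turing degrees, rigidity was recently proved by \citet{OpenAI}. That proof composes a reduction with itself an unbounded number of times, which is not possible within polynomial time.

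We settle the question for $\Dp$, and for each of its {\em cones} $\Dp(\geq\dg{a}):=\{\dg{x}:\dg{x}\geq\dg{a}\}$.

\begin{thm}\label{main}
If $\pi$ is an order isomorphism from $\Dp(\geq\dg{a})$ onto $\Dp(\geq\dg{b})$, then $\dg{a}=\dg{b}$ and $\pi$ is the identity. In particular, $\Dp$ is rigid.
\end{thm}

No definability or regularity assumption is made on $\pi$. The theorem concerns the degrees of all reals, and does not decide whether the countable structure $\Rp$ is rigid.

Our tools for the time bounds resemble the {\em partition systems} of \citet{BW}. In their work on randomness below complete theories of arithmetic, one real is read as a system of partitions, and a second real carries information through the cells that it visits. A union bound shows that a random partition splits every large set in a given small family. We use a similar splitting property to bound the length of the oracle queries needed to undo $\pi$. We then use a map that reads off cells to bound the running time.

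The cone above the degree of $a$ is the structure of the polynomial-time degrees relative to the oracle $a$. So this structure, as an abstract order, determines the class $\PP^a$.

\begin{coro}\label{cor}
The following hold.
\begin{enumerate}[\hspace{0.3cm}(a)]
\item The polynomial-time Turing degrees relative to $a$ and relative to $b$ are isomorphic iff $\PP^a=\PP^b$.
\item The degrees of the $\NP$-hard sets are isomorphic to $\Dp$ iff $\PP=\NP$.
\end{enumerate}
\end{coro}

Notation and earlier work are reviewed in \S\ref{background}, and the proofs occupy \S\ref{proof}. In \S\ref{end} we discuss what remains open, including the case of $\Rp$.

\section{Background and state-of-the-art}\label{background}
A survey of the polynomial-time degrees is given by \citet{AS}. Let $\twome$ be the set of reals, let $2^n$ be the set of strings of length $n$, and let $\ast$ denote concatenation. List the strings as $s_0,s_1,\dots$ by length and then lexicographically, so $|s_i|=\lfloor\log_2(i+1)\rfloor$. A real $x$ is identified with the set $\{s_i: x(i)=1\}$, and we write $x(s_i)$ for $x(i)$.

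\subsection{Polynomial-time operators}\label{operators}
Let $x+y$ be the bitwise sum modulo 2, and let $x\oplus y:=\{0\ast s: s\in x\}\cup\{1\ast s:s\in y\}$. Put
\[
x_{\leq n}:=\{s\in x: |s|\leq n\}
\hspace{0.5cm}\textrm{and}\hspace{0.5cm}
V_n:=\{x: x_{\leq n}=\emptyset\}.
\]
Then $V_n$ is an open subgroup of $(\twome,+)$. Its finitely many cosets are the {\em cylinders of level $n$}, and we always write them as $c+V_n$ with $c=c_{\leq n}$. A {\em box} is a finite product of cylinders of the same level.

\begin{defi}
An {\em $a$-operator} is a map $\Gamma:(\twome)^k\to\twome$ such that $\Gamma(x_1,\dots,x_k)(s)$ is computed by a Turing machine with oracles $a,x_1,\dots,x_k$, whose running time for all $x_1,\dots,x_k$ is bounded by a fixed polynomial in $|s|$. We write $x\leq^a y$ if $x=\Gamma(y)$ for some $a$-operator $\Gamma$.
\end{defi}

The $a$-operators are total and continuous. There are countably many of them, and they are closed under composition. Since any machine can be given a clock, $x\leq^a y$ iff $x\leq_p y\oplus a$. Hence $x\mapsto x\oplus a$ identifies the $\leq^a$-degrees with the cone above the degree of $a$. The least $\leq^a$-degree is $\PP^a$, and $\oplus$ gives least upper bounds.

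The {\em $i$th column} of $x$ is the real $x^{[i]}$ with $x^{[i]}(j):=x(2^i(2j+1)-1)$. The columns identify $\twome$ with $(\twome)^{\omega}$. Let $\iota_i(x)$ be the real whose $i$th column is $x$ and whose other columns are empty. The positions in the $i$th column are strings of length at least $i$, so:
\begin{equation}\label{columns}
N>n\ \Rightarrow\ c+\iota_N(x)\in c+V_n\ \textrm{ and }\ (c+\iota_N(x))^{[N]}=x
\end{equation}
for each cylinder $c+V_n$ and each $x$. The maps $\iota_i$ and $x\mapsto x^{[i]}$ are additive $\emptyset$-operators. If $\Gamma$ is a unary $a$-operator then so is the map $\Gamma^{\infty}$ given by $\Gamma^{\infty}(x)^{[i]}:=\Gamma(x^{[i]})$.

\subsection{Automorphisms of degree structures}\label{earlier}
For the Turing degrees it is known that:
\begin{enumerate}[\hspace{0.3cm}(i)]
\item not all cones are isomorphic \citep{Shore}
\item every automorphism is the identity on some cone \citep{NS}
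\item every automorphism is induced by an arithmetic function on the reals \citep{SW}
\item every automorphism is the identity \citep{OpenAI}.
\end{enumerate}
Before (iv), \citet{KH18} had excluded nontrivial automorphisms induced by permutations of the integers. For the truth-table degrees, the analogue of (ii) is due to \citet{Anderson}, and a recent study of their automorphisms through Baire measurable functions is \citep{KH26}.

Less is known in the presence of time bounds:
\begin{itemize}
\item $\Rp$ is dense \citep{Ladner}
\item $\Rp$ interprets first-order arithmetic and $\Dp$ interprets second-order arithmetic \citep{SS}
\item some ideal of $\Rp$ has a nontrivial automorphism \citep{HS}.
\end{itemize}

The closest earlier work is the proof of (iv). It takes the function given by (iii) and uses Baire category to find fixed reductions that simulate addition locally. It recovers a real by iterating these reductions, and removes the auxiliary oracles by cone avoidance. We borrow the use of addition, category and cone avoidance from there.

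Two parts of that proof are unavailable for $\leq_p$. We know of no earlier analogue of (iii), so we prove a representation theorem in \S\ref{representation}. More seriously, composing $k$ reductions of running time $n^2$ only gives the bound $n^{2^k}$, both for the time and for the length of the queries. This obstacle is the subject of \S\ref{partitions}--\S\ref{time}.

\subsection{Baire category}\label{category}
Say that $A$ is {\em thick} in an open set $U$ if it has nonmeager intersection with every nonempty open subset of $U$. We use the following standard facts about finite powers of $\twome$ \citep[\S 8]{Kechris}:
\begin{itemize}
\item every nonmeager set is thick in some box
\item a Borel set which is thick in $U$ is comeager in $U$
\item if $A$ lacks the Baire property, then $A$ and its complement are both thick in some box
\item a Baire measurable function has a continuous restriction to some comeager set
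\item (Kuratowski--Ulam) a Borel set is comeager in $U\times V$ iff comeager many $u\in U$ have a section which is comeager in $V$.
\end{itemize}
\citet{Oxtoby} showed that a countable product of second countable Baire spaces is a Baire space. A set which is thick in $\twome$ is a dense Baire subspace, so:
\begin{equation}\label{product}
\textrm{if each $A_i$ is thick in $\twome$, then $\{x:\forall i\ x^{[i]}\in A_i\}$ is nonmeager.}
\end{equation}
Since operators are total, the usual category arguments take a simple form.

\begin{lem}\label{baire}
Let $a,u,v$ be reals.
\begin{enumerate}[\hspace{0.3cm}(a)]
\item If $u\leq^a v\oplus x$ for a nonmeager set of $x$, then $u\leq^a v$.
\item Suppose that $\varphi,\psi:(\twome)^k\to\twome$ are continuous and $\varphi(x)\leq^a\psi(x)$ for all $x$. Then every box contains a box on which $\varphi=\Gamma\circ\psi$ for a single $a$-operator $\Gamma$.
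\end{enumerate}
\end{lem}
\begin{proof}
For (a), one of the countably many closed sets $\{x:\Gamma(v\oplus x)=u\}$ contains a cylinder. So it contains a finite set $x$, which can be built into the machine. For (b), every box is covered by the countably many closed sets $\{x:\varphi(x)=\Gamma(\psi(x))\}$.
\end{proof}

\section{Rigidity for cones of polynomial-time degrees}\label{proof}
Fix reals $a,b$ and an order isomorphism $\pi$ from the $\leq^a$-degrees onto the $\leq^b$-degrees. For a real $x$, let $\pi(x)$ be the image of its degree, viewed as a set of reals. Let $y\leq^b\pi(x)$ mean that $y$ is reducible to the members of $\pi(x)$, and use the same conventions for $\pi^{-1}$.

The map $\pi$ preserves joins and the least degree. Applying Lemma \ref{baire}(a) to a member of $\pi^{-1}(y)$ gives:
\begin{equation}\label{avoid}
\textrm{if $y\leq^b\pi(v\oplus x)$ for a nonmeager set of $x$, then $y\leq^b\pi(v)$.}
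\end{equation}
Everything we prove about $\pi$ also holds for $\pi^{-1}$, with $a$ and $b$ exchanged.

\subsection{Outline of the proof}\label{outline}
A {\em representation} of $\pi$ is a continuous $F:\twome\to\twome$ with $F(x)\in\pi(x)$ for all $x$. In \S\ref{representation} we show that one exists. In \S\ref{lifting} we find a representation $F$ with a continuous left inverse $H$, the {\em decoder}, such that every $a$-operator on decoded reals can be simulated by a $b$-operator on their codes.

It then suffices to show that $H$ is a $b$-operator, since this gives $x=H(F(x))\leq^b\pi(x)$ for all $x$. Initially we have no information about the complexity of $H$.

Reading a real as a partition system, in \S\ref{partitions} we define a single operator which can copy any bit at length $n$ to a position of length $m=\lceil\sqrt{n}\,\rceil$. Its simulation $E$ satisfies
\[
H(u)(s)=H(E(u,v))(0^m)
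\]
whenever $|s|=n$ and $H(v)$ points to $s$. So decoding at length $n$ reduces to decoding at length $m$. Two problems have to be solved before this recursion becomes efficient.

First, each application of $E$ may raise the length of the queries to a power. In \S\ref{use} we show that $H$ never depends on very long strings, so the oracle can be truncated at each level of the recursion.

Second, we have to produce $v$. In \S\ref{time} we build it in polynomially many steps, each of which adds one bit to $H(v)$. After each step we keep only the part of the oracle that the decoder has inspected, so that the steps are never composed with each other.

\subsection{A continuous representation}\label{representation}
We start from the familiar idea of coding a real by the members of an independent sequence that lie below a degree; compare \citet{NS} and \citet{SW}.

\begin{lem}\label{candidates}
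There are Borel functions $f_e:\twome\to\twome$, $e\in\omega$, such that for comeager many $x$ there exists $e$ with $f_e(x)\in\pi(x)$.
\end{lem}
\begin{proof}
Let $g_{-i}$ denote the result of emptying the $i$th column of $g$. Lower cones are countable, so by the Kuratowski--Ulam theorem we can fix $g$ with $g^{[i]}\not\leq^b g_{-i}$ for all $i$. Choose
\[
h\in\pi^{-1}(g),\hspace{0.5cm} h_i\in\pi^{-1}(g^{[i]}),\hspace{0.5cm} k_i\in\pi^{-1}(g_{-i}).
\]
Let $(\Gamma_e)$ list the unary $a$-operators, and define Borel functions $f_e$ by
\[
f_e(x)(i)=1\iff h_i\leq^a\Gamma_e(h\oplus x).
\]
Since $h_i\not\leq^a k_i$, Lemma \ref{baire}(a) shows that comeager many $x$ satisfy $h_i\not\leq^a k_i\oplus x$ for all $i$. Fix such an $x$ and some $y\in\pi(x)$. Then $g^{[i]}\not\leq^b g_{-i}\oplus y$ for all $i$.

Let $z$ be obtained from $g$ by emptying each column $i$ with $y(i)=0$. If $y(i)=1$ then $g^{[i]}\leq^b z$. If $y(i)=0$ then $z\leq^b g_{-i}\oplus y$, so $g^{[i]}\not\leq^b z$. Finally $z\leq^b g\oplus y$, so there is $e$ with $\Gamma_e(h\oplus x)\in\pi^{-1}(z)$. For this $e$ we have $f_e(x)=y$.
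\end{proof}

So far $e$ may depend on $x$ in an arbitrary way. We show that it can be chosen measurably.

\begin{lem}\label{property}
If $f:\twome\to\twome$ is Borel, then $A:=\{x:f(x)\leq^b\pi(x)\}$ has the Baire property.
\end{lem}
\begin{proof}
Otherwise $A$ and its complement are both thick in some cylinder $c+V_n$. The map $x\mapsto c+x+x_{\leq n}$ preserves degrees and sends each cylinder of level $n$ homeomorphically onto $c+V_n$. After composing $f$ with it, we may assume that $A$ and its complement are thick in $\twome$.

By \eqref{product}, for each $\xi\in\twome$ the set
\[
Z_{\xi}:=\{x:\forall i\ (x^{[i]}\in A\iff \xi(i)=1)\}
\]
is nonmeager. So by Lemma \ref{candidates} there are an index $d$ and a cylinder $W$ such that
\[
Z'_{\xi}:=\{x\in Z_{\xi}: f_d(x)\in\pi(x)\}\ \textrm{ is thick in $W$.}
\]
There are only countably many pairs $(d,W)$, so some pair serves two distinct $\xi,\eta$. We may assume that $\xi(i)=1$ and $\eta(i)=0$ for some $i$.

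Identify $x$ with the pair $(u,v)$, where $u=x^{[i]}$ and $v$ has the remaining columns of $x$, in order. This is a homeomorphism of $\twome$ with $\twome\times\twome$, and $x\equiv_p u\oplus v$. The Borel relation
\begin{equation}\label{first}
f(u)\leq^b f_d(x)
\end{equation}
holds on $Z'_{\xi}$, hence on a comeager subset of $W$. By Lemma \ref{candidates} there are indices $j,k$ and a nonmeager $Z\subseteq Z'_{\eta}\cap W$ on which we have \eqref{first}, $f_j(u)\in\pi(u)$ and $f_k(v)\in\pi(v)$. Since $\pi$ preserves joins, the Borel relation
\begin{equation}\label{second}
f(u)\leq^b f_j(u)\oplus f_k(v)
\end{equation}
holds on $Z$. Take a box $U\times V$ in which $Z$ is thick, so that \eqref{second} holds on a comeager subset of it.

Both projections of $Z\cap(U\times V)$ are nonmeager. By the Kuratowski--Ulam theorem, the first projection contains some $u$ such that \eqref{second} holds for comeager many $v\in V$. For this $u$ we have $f_j(u)\in\pi(u)$ and $u\notin A$. Every $v$ in the second projection has $f_k(v)\in\pi(v)$. Hence $f(u)\leq^b\pi(u\oplus v)$ for a nonmeager set of $v$. By \eqref{avoid} we get $u\in A$, a contradiction.
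\end{proof}

The last step is an automatic continuity argument in the style of \citet{Pettis}.

\begin{lem}\label{continuous}
There exists a representation of $\pi$.
\end{lem}
\begin{proof}
Let $A_e:=\{x:f_e(x)\leq^b\pi(x)\}$. Let $f(x):=f_e(x)$ for the least $e$ such that $x\in A_e$ and $f_d(x)\leq^b f_e(x)$ for all $d$ with $x\in A_d$. By Lemma \ref{candidates}, for comeager many $x$ this is defined and belongs to $\pi(x)$. By Lemma \ref{property}, $f$ is Baire measurable. So there is a comeager $C$ such that $f(x)\in\pi(x)$ for $x\in C$ and the restriction of $f$ to $C$ is continuous.

The set $D:=\{(r,z): r,z,r+z\in C\}$ is comeager. For each $(r,z)\in D$ there are $b$-operators $\Psi,\Psi'$ with
\begin{equation}\label{sums}
f(z)=\Psi(f(r),f(r+z))
\hspace{0.5cm}\textrm{and}\hspace{0.5cm}
f(r+z)=\Psi'(f(r),f(z)).
\end{equation}
Some pair $\Psi,\Psi'$ works on a subset of $D$ which is dense in a box $U\times V$. By continuity it works on all of $D\cap(U\times V)$.

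Let $z\in V$ be arbitrary, and let $z_n\to z$ with $z_n\in C\cap V$. For comeager many $r\in U$, the reals $r$, $r+z$ and all $r+z_n$ belong to $C$. For such $r$, \eqref{sums} shows that $f(z_n)$ converges to $\Psi(f(r),f(r+z))$. Since the limit exists for every such sequence $(z_n)$, the restriction of $f$ to $C\cap V$ has a continuous extension $\bar f$ to $V$. Moreover, for each $z\in V$, both equations in \eqref{sums} hold with $\bar f(z)$ in place of $f(z)$, for comeager many $r\in U$.

The first equation gives $\bar f(z)\leq^b\pi(z\oplus r)$ for these $r$, so $\bar f(z)\leq^b\pi(z)$ by \eqref{avoid}. Now let $w\in\pi^{-1}(\bar f(z))$. The second equation gives $r+z\leq^a w\oplus r$, hence $z\leq^a w\oplus r$, for these $r$. So $z\leq^a w$ by Lemma \ref{baire}(a).

Therefore $\bar f(z)\in\pi(z)$ for all $z\in V$. If $V=c+V_n$ and $N>n$, then $x\mapsto\bar f(c+\iota_N(x))$ is a representation.
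\end{proof}

\subsection{Lifting the operators}\label{lifting}
\begin{defi}[Lifts]
An $a$-operator $\Gamma$ {\em lifts} through a representation $F$ if there is a $b$-operator $\Gamma^F$ such that, for all $x_1,\dots,x_k$:
\[
F(\Gamma(x_1,\dots,x_k))=\Gamma^F(F(x_1),\dots,F(x_k)).
\]
\end{defi}
The operators that lift are closed under composition. Constants $c\in\PP^a$ always lift, because $F(c)\in\PP^b$.

\begin{lem}\label{lifts}
There is a representation $F$ of $\pi$ through which every $a$-operator lifts.
\end{lem}
\begin{proof}
Let $f$ be any representation. We modify it so that addition lifts, and then treat the other operators.

{\em Addition.} Three applications of Lemma \ref{baire}(b) give a box $(c+V_n)\times(d+V_n)$ such that, for $x,y\in V_n$, each of
\[
f(c+x),\hspace{0.5cm} f(d+y),\hspace{0.5cm} f(c+d+x+y)
\]
is obtained from the other two by a fixed $b$-operator. Using the constants $f(c),f(d)\in\PP^b$, we can therefore pass:
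\begin{itemize}
\item from $f(c+y)$ to $f(c+d+y)$, and then to $f(d+y)$
\item from $f(c+x)$ and $f(d+y)$ to $f(c+d+x+y)$, and then to $f(c+x+y)$.
\end{itemize}
So there is a $b$-operator $\Psi$ with
\begin{equation}\label{addition}
f(c+x+y)=\Psi(f(c+x),f(c+y))\hspace{0.5cm}\textrm{for all $x,y\in V_n$.}
\end{equation}
Let $K:=\{x\in V_n:f(c+x)=f(c)\}$. If $x,y\in V_n$ and $f(c+x)=f(c+y)$, then \eqref{addition} gives $f(c+x+y)=f(c+y+y)$, so $x+y\in K$. In particular $K$ is a closed subgroup. It is contained in $\PP^a$, so it is countable and has an isolated point. By translation $\emptyset$ is isolated in $K$, so $K\cap V_m=\{\emptyset\}$ for some $m\geq n$.

Let $F(x):=f(c+\iota_{m+1}(x))$. This is an injective representation, and addition lifts through it by \eqref{addition}.

{\em Additive operators.} Let $L$ be a unary $a$-operator with $L(x+y)=L(x)+L(y)$. By Lemma \ref{baire}(b), some $b$-operator takes $F(x)$ to $F(L(x))$ for all $x$ in some cylinder $U$. Every cylinder of the same level has the form $d+U$ with $d$ finite. Since
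\[
L(x)=L(x+d)+L(d)
\]
and addition and constants lift, some $b$-operator does the same for $x\in d+U$. The images of these finitely many cylinders under $F$ are disjoint compact sets. So a fixed finite part of $F(x)$ tells which operator to apply, and $L$ lifts.

{\em All operators.} Let $\Gamma$ be a unary $a$-operator. By Lemma \ref{baire}(b), some $b$-operator takes $F(z)$ to $F(\Gamma^{\infty}(z))$ for all $z$ in some cylinder $c'+V_{n'}$. For $N>n'$ we have
\[
\Gamma(x)=\big(\Gamma^{\infty}(c'+\iota_N(x))\big)^{[N]}
\]
by \eqref{columns}, and the argument of $\Gamma^{\infty}$ always lies in that cylinder. The other operations in this expression lift, so $\Gamma$ lifts. Finally, a $k$-ary $a$-operator is a unary one applied to $\iota_1(x_1)+\dots+\iota_k(x_k)$.
\end{proof}

Fix $F$ as in Lemma \ref{lifts}, and let $G$ be given by the same lemma for $\pi^{-1}$. We write composition as juxtaposition.

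\begin{lem}\label{inverse}
The map $GF$ is an $a$-operator and $FG$ is a $b$-operator. Moreover, there is an $a$-operator $\Lambda$ such that $\Lambda GF$ is the identity.
\end{lem}
\begin{proof}
The map $GF$ is continuous and preserves $\leq^a$-degrees. By Lemma \ref{baire}(b) there are $a$-operators $\Theta,\Lambda_0$ and a cylinder $c+V_n$ on which $GF(x)=\Theta(x)$ and $\Lambda_0GF(x)=x$.

Fix $N>n$ and let $J(x):=c+\iota_N(x)$ and $R(x):=x^{[N]}$. By \eqref{columns}, $J$ maps into the cylinder and $RJ$ is the identity. Lifting through $F$ and then through $G$, we get $a$-operators $J',R'$ with $GFJ=J'GF$ and $GFR=R'GF$. Hence
\[
GF=GFRJ=R'GFJ=R'\Theta J
\]
is an $a$-operator, and the claim about $FG$ is symmetric. For $\Lambda:=R\Lambda_0J'$ we have $\Lambda GF=R\Lambda_0GFJ=RJ$, which is the identity.
\end{proof}

The {\em decoder} is the continuous map $H:=\Lambda G$. It matters that the next lemma holds for all reals $u_i$, and not only for those in the range of $F$. This is what will allow us to alter an oracle during a computation.

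\begin{lem}\label{decoder}
The map $HF$ is the identity. For each $a$-operator $\Gamma$ there is a $b$-operator $\widetilde\Gamma$ such that, for all $u_1,\dots,u_k$:
\[
H(\widetilde\Gamma(u_1,\dots,u_k))=\Gamma(H(u_1),\dots,H(u_k)).
\]
\end{lem}
\begin{proof}
By Lemma \ref{inverse}, $HF$ is the identity and $FH=F\Lambda G=\Lambda^F FG$ is a $b$-operator. Let
\[
\widetilde\Gamma(u_1,\dots,u_k):=\Gamma^F(FH(u_1),\dots,FH(u_k)).
\]
This equals $F(\Gamma(H(u_1),\dots,H(u_k)))$, and it remains to apply $H$.
\end{proof}

\subsection{Partition systems}\label{partitions}
In the terminology of \citet{BW}, we read a real $x$ as a system of partitions: it divides the strings of each length into two {\em cells}, the members and the non-members of $x$. We do not need their requirement that the cells be nested and of equal size. A second real selects strings, and we record the cells in which these fall.

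\begin{defi}[Cell map]
Let $y\langle m\rangle$ be the string obtained from the first $m^2+1$ bits of $y$ by deleting the last 1 and everything after it. If there is no 1, let it be the empty string. Define
\[
x[y]:=\{t: y\langle |t|\rangle\in x\}.
\]
\end{defi}
The map $(x,y)\mapsto x[y]$ is an $\emptyset$-operator. If $|t|=m$ and $|s|\leq m^2$, then:
\begin{equation}\label{cell}
\textrm{$y$ begins with $s\ast 1\ast 0^{m^2-|s|}$}\hspace{0.3cm}\Rightarrow\hspace{0.3cm} x[y](t)=x(s).
\end{equation}
In \citep{BW} the sets to be split are the levels of an effectively closed tree above its nodes. Here they are the {\em rectangles} in $2^{2n}$, namely the sets $\{\alpha\ast\beta:\alpha\in A,\ \beta\in B\}$ with $A,B\subseteq 2^n$.

\begin{lem}\label{split}
For each $n$ there is a partition of $2^{2n}$ into two cells such that every rectangle with at least $2^{n+2}$ members meets both cells.
\end{lem}
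\begin{proof}
Choose the cell of each string independently, by a fair coin. A given rectangle of this size lies inside one cell with probability at most $2^{1-2^{n+2}}$. There are at most $2^{2^{n+1}}$ rectangles, so the probability of failure is at most $2^{1-2^{n+1}}<1$.
\end{proof}

\subsection{Bounding the length of the queries}\label{use}
Suppose that one bit of $G(x)$ depends on a very long string. We can place the output of the cell map at that string. A few queries to two separate oracles then determine a cell of a large partition, and this is excluded by the rectangle argument of \citet{Yao}.

\begin{lem}\label{length}
There is an increasing polynomial $p$ such that $H(u)(s)=H(u_{\leq p(|s|)})(s)$ for all $u,s$.
\end{lem}
\begin{proof}
Since $H=\Lambda G$ and $\Lambda$ makes queries of polynomial length, it suffices to prove the same statement for $G$. The operator
\[
\Gamma(x,y,w,u,v):=x+\big(y\cap w[u+v]\big)
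\]
lifts through $G$ to an $a$-operator $\Gamma^G$. Let the polynomial $q$ bound the running time of a machine for $\Gamma^G$.

Fix a string $t$. Call $s$ {\em relevant} if $G(x)(t)\neq G(x+\{s\})(t)$ for some $x$. By compactness, the function $x\mapsto G(x)(t)$ depends on finitely many bits of $x$. Changing these one at a time shows that it depends only on the bits at relevant strings. So it suffices to show that every relevant $s$ has $|s|\leq q(|t|)+2$.

Let $x$ witness that $s$ is relevant, and assume that $n:=|s|\geq 2$. Let $w\subseteq 2^{2n}$ be one of the cells given by Lemma \ref{split}. For $\alpha,\beta\in 2^n$ consider the reals
\[
u_{\alpha}:=\alpha\ast 0^{\omega}
\hspace{0.5cm}\textrm{and}\hspace{0.5cm}
v_{\beta}:=0^n\ast\beta\ast 1\ast 0^{\omega}.
\]
Since $2n\leq n^2$, \eqref{cell} gives $w[u_{\alpha}+v_{\beta}](s)=w(\alpha\ast\beta)$. So $\Gamma(x,\{s\},w,u_{\alpha},v_{\beta})$ is $x+\{s\}$ if $\alpha\ast\beta\in w$, and is $x$ otherwise. By the choice of $x$, the cell of $\alpha\ast\beta$ is determined by the bit
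\[
\Gamma^G\big(G(x),G(\{s\}),G(w),G(u_{\alpha}),G(v_{\beta})\big)(t).
\]
Group the strings $\alpha\ast\beta$ according to the sequence of oracle answers received in this computation. There are at most $2^{q(|t|)}$ groups, and each lies inside one cell.

The sequence of answers determines the queries. So membership in a group is the conjunction of a condition on $G(u_{\alpha})$ and a condition on $G(v_{\beta})$, and each group is a rectangle. By Lemma \ref{split}:
\[
2^{2n}\leq 2^{q(|t|)}\cdot 2^{n+2}
\]
and hence $n\leq q(|t|)+2$.
\end{proof}

{\em Remark.} Since $w$ is supplied as an oracle, its complexity is irrelevant. The explicit hard functions of communication complexity could also be used here.

\subsection{Bounding the running time}\label{time}
For $i<2$ the map $x\mapsto i\ast x$, which puts one bit in front of a real, is an $\emptyset$-operator. Applying Lemma \ref{decoder} to these two maps and to the cell map, we get $b$-operators $S_0,S_1,E$ such that, for all $u,v$:
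\begin{equation}\label{simulate}
H(S_i(v))=i\ast H(v)
\hspace{0.5cm}\textrm{and}\hspace{0.5cm}
H(E(u,v))=H(u)[H(v)].
\end{equation}
From now on we only use \eqref{simulate} and Lemma \ref{length}.

\begin{lem}\label{fast}
The decoder $H$ is a $b$-operator.
\end{lem}
\begin{proof}
Given $n$, put
\[
m:=\lceil\sqrt{n}\,\rceil,\hspace{0.5cm} M:=m^2+1,\hspace{0.5cm}\ell:=\lfloor\log_2 M\rfloor.
\]
The strings $s_0,\dots,s_{M-1}$ have length at most $\ell$. Fix $n_0\geq 2$ such that
\begin{equation}\label{small}
n>n_0\hspace{0.3cm}\Rightarrow\hspace{0.3cm} 2\leq\ell\leq n^{1/12}\ \textrm{ and }\ 2\leq m\leq n^{2/3}.
\end{equation}

{\em Algorithm.} We define a recursive procedure $\Alg^u(s)$, with access to $b$, whose queries to $u$ have length at most $p(|s|)$. Let $n:=|s|$ and $u':=u_{\leq p(n)}$.

If $n\leq n_0$, read $u'$ and output $H(u')(s)$ from a finite table. Otherwise let $\sigma:=s\ast 1\ast 0^{m^2-n}$, a string of length $M$, and proceed as follows.
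\begin{enumerate}[\hspace{0.3cm}(1)]
\item Build finite lists of strings $v_0,\dots,v_M$, starting with $v_0:=\emptyset$. Given $v_j$, let $i:=\sigma(M-1-j)$ and run $\Alg$ with oracle $S_i(v_j)$ on each of $s_0,\dots,s_{M-1}$. Let $v_{j+1}$ consist of the queries to this oracle which were answered positively.
\item Run $\Alg$ with oracle $E(u',v_M)$ on the string $0^m$, and output the result.
\end{enumerate}
The oracles in (1) and (2) are not written out. Each query to them is answered, when it is made, by running the machine for $S_i$ or $E$.

{\em Correctness.} We show by induction on $n$ that $\Alg^u(s)=H(u)(s)$ for every oracle $u$. For $n\leq n_0$ this is Lemma \ref{length}. For $n>n_0$, all recursive calls have shorter inputs, by \eqref{small}.

In (1), the oracles $v_{j+1}$ and $S_i(v_j)$ agree on every query that was made. So $\Alg$ has the same runs on $s_0,\dots,s_{M-1}$ with either oracle. By the induction hypothesis and \eqref{simulate}:
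\[
\textrm{$H(v_{j+1})$ and $i\ast H(v_j)$ have the same first $M$ bits.}
\]
It follows that $H(v_j)$ begins with the last $j$ bits of $\sigma$, for each $j\leq M$. In particular $H(v_M)$ begins with $\sigma$. By the induction hypothesis, \eqref{simulate}, \eqref{cell} and Lemma \ref{length}, the output in (2) is
\[
H(E(u',v_M))(0^m)=H(u')[H(v_M)](0^m)=H(u')(s)=H(u)(s).
\]

{\em Running time.} View $\Alg$ as a program with subroutines, which receives its oracle as a subroutine. Let $T(n)\geq 1$ be the maximum number of steps that it takes on inputs of length at most $n$, over all oracles $u$. Here an answer from $u$ or $b$ counts as one step, and all other work is counted in full.

Let $n>n_0$. Each list $v_j$ has at most $M\cdot T(\ell)$ entries, of length at most $p(n)$. The machines for $S_i$ and $E$ are only run on inputs of length at most $p(n)$. So each such run, including its searches through a list, takes $n^{O(1)}\cdot T(\ell)$ steps.

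Stage (1) makes $M^2$ recursive calls, each with at most $T(\ell)$ steps and queries. Stage (2) makes one call, with at most $T(m)$ steps and queries. Hence there is a constant $c$ such that the number of steps on inputs of length $n>n_0$ is at most
\[
n^{c}\cdot T(\ell)^2\cdot T(m).
\]
Choose $d\geq 6c$ so large that $T(n)\leq n^d$ for $2\leq n\leq n_0$. For $n>n_0$, by induction and \eqref{small}, the displayed bound is at most
\[
n^{c+d/6+2d/3}\leq n^d.
\]
So $T(n)\leq n^d$ for all $n\geq 2$. An oracle Turing machine simulates this program with polynomial overhead, so $H$ is a $b$-operator.
\end{proof}

\subsection{Completing the proofs of Theorem \ref{main} and Corollary \ref{cor}}
Let $\pi$ be as in Theorem \ref{main} and choose $a\in\dg{a}$, $b\in\dg{b}$. As in \S\ref{operators}, view $\pi$ as an isomorphism from the $\leq^a$-degrees onto the $\leq^b$-degrees.

Let $\dg{x}\geq\dg{a}$ and $x\in\dg{x}$. Then $F(x)\oplus b$ has polynomial-time degree $\pi(\dg{x})$. By Lemmas \ref{decoder} and \ref{fast}:
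\[
x=H(F(x))\leq_p F(x)\oplus b.
\]
So $\dg{x}\leq\pi(\dg{x})$ for all $\dg{x}\geq\dg{a}$. The same argument for $\pi^{-1}$ gives $\dg{y}\leq\pi^{-1}(\dg{y})$ for all $\dg{y}\geq\dg{b}$. Taking $\dg{y}:=\pi(\dg{x})$, we conclude that $\pi(\dg{x})=\dg{x}$. In particular $\dg{b}=\pi(\dg{a})=\dg{a}$. \qed

{\bf Proof of Corollary \ref{cor}.}
The two structures in (a) are the cones above the degrees of $a$ and $b$. By Theorem \ref{main} they are isomorphic iff $a\equiv_p b$, that is, iff $\PP^a=\PP^b$. The degrees of the $\NP$-hard sets form the cone above the degree of an $\NP$-complete set $a$. So (b) is the case $b=\emptyset$ of (a). \qed

\section{Conclusion and discussion}\label{end}
The order of the polynomial-time Turing degrees has no symmetries, and each degree is determined by the isomorphism type of the cone above it. In particular, the automorphism found by \citet{HS} does not extend to $\Dp$.

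The main question left open is whether $\Rp$ is rigid. The obstacle lies in \S\ref{representation}, which applies category to noncomputable functions. To see that the rest adapts, suppose that an automorphism of $\Rp$ is induced by a computable homeomorphism of $\twome$. Then injectivity in Lemma \ref{lifts} is given, and from \S\ref{lifting} on we need category only through Lemma \ref{baire}(b), for computable $\varphi,\psi$. For such maps it is enough to assume the hypothesis at computable points: if the conclusion fails, a computable finite extension argument gives a point at which every operator fails. So every automorphism of $\Rp$ of this kind is the identity.

We also ask:
\begin{enumerate}[\hspace{0.3cm}(i)]
\item is $\Dp$ biinterpretable with second-order arithmetic? In particular, is the degree of the $\NP$-complete sets first-order definable in $\Dp$?
\item are the degrees of nonadaptive polynomial-time reducibility rigid?
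\item are the degrees of randomized polynomial-time reducibility rigid?
\end{enumerate}
For the Turing degrees, \citet{SW} showed that biinterpretability is equivalent to rigidity, and we do not know the analogue for $\Dp$. Our proof does not answer (ii), because the cell map is adaptive: it has to read one oracle before it knows where to query the other. It does not answer (iii) either, because a bounded-error reduction need not be defined on every oracle, while our decoder has to be total.

\end{document}
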